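\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmintr}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathcal B}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}

\begin{document}

\title{Calabi--Yau degenerations with trivial symplectic monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq4$ we construct degenerations of Calabi--Yau and of canonically polarised manifolds whose symplectic monodromy is trivial for all K\"ahler classes, but which have no smooth K\"ahler filling after any base change. They lie in three-parameter families with a single singular fibre, obtained from the cone over the Grassmannian $\mathrm{Gr}(2,5)$.
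\end{abstract}

\maketitle

\section{Introduction}

By the stable reduction theorem, a degenerating family of curves of genus at least two can be completed by a smooth curve, after a base change, precisely if its monodromy has finite order in the mapping class group. For K3 surfaces the action on cohomology already decides the matter, see Kulikov \cite{kul} and Persson--Pinkham \cite{pp}. Koll\'ar--Laza--Sacc\`a--Voisin \cite{klsv} extended this to hyperk\"ahler manifolds, allowing birational changes of the fibres. The \emph{filling-in problem} asks for a monodromy criterion of this kind for other projective manifolds.

Neither cohomology nor differential topology provides one. This was shown by Friedman \cite{fr}, Morgan \cite{mor} and Voisin \cite{voi}, and for Calabi--Yau manifolds by Wang \cite{wang} and Cynk--van Straten \cite{cvs}. The basic examples acquire an $A_2$-singularity in dimension three or a node in dimension four.

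However, the monodromy of a projective family is a symplectic mapping class, and as such it does notice these singularities. Seidel \cite{sei00} proved that their monodromy has infinite order in the symplectic mapping class group of the Milnor fibre. By Barth--Geiges--Zehmisch \cite{bgz} the same holds for every non-empty product of right-handed Dehn twists on a Liouville manifold. Results for closed manifolds are due to Seidel \cite{sei08} and Tonkonog \cite{ton}. This leaves the symplectic form of the filling-in problem: \emph{Can a degeneration with trivial symplectic monodromy be filled in smoothly?} We show that the answer is negative from dimension four on.

\subsection{Main result}

Let $\Delta\subset\C$ be a disc about the origin. A {\bf degeneration} is a flat projective family $X\to\Delta$ whose fibres $X_\lambda$, $\lambda\neq0$, are smooth and connected. By a {\bf smooth filling} we mean a proper holomorphic submersion $Y$ onto a disc about the origin such that
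\begin{itemize}
\item the central fibre $Y_0$ is K\"ahler, and
\item for some $k\geq1$ there are isomorphisms $Y_\lambda\cong X_{\lambda^k}$ for all small $\lambda\neq0$.
\end{itemize}
Thus a base change is allowed, and the isomorphisms need not depend continuously on $\lambda$.

Equip the fibres over a circle about the origin with smoothly varying K\"ahler forms of locally constant cohomology class. Moser's argument \cite{mos} identifies these fibres symplectically as one goes along the circle. The return map, which is well defined up to symplectic isotopy, is the {\bf symplectic monodromy}.

We call a projective $n$-fold {\bf Calabi--Yau} if it is simply connected, has trivial canonical bundle, and satisfies $H^i(\OO)=0$ for $0<i<n$. It is {\bf canonically polarised} if its canonical bundle is ample.

\begin{thmintr}
\label{thm:main}
For every $n\geq4$ there is a flat projective family $\XX\to T$ over a ball $T\subset\C^3$ about the origin with the following properties.
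\begin{enumerate}
\item[(i)] All fibres $X_t$, $t\neq0$, are smooth Calabi--Yau $n$-folds.
\item[(ii)] Let $c\colon\Delta\to T$ be holomorphic with $c^{-1}(0)=\{0\}$. For every choice of K\"ahler forms as above, the symplectic monodromy of the degeneration $c^*\XX$ is Hamiltonian isotopic to the identity.
\item[(iii)] None of these degenerations has a smooth filling.
\end{enumerate}
The same holds with simply connected canonically polarised $n$-folds in place of Calabi--Yau $n$-folds.
\end{thmintr}

If $n$ is divisible by four, the smooth fibres can be chosen to have Picard number one and $X_0$ to have isolated singularities, see Proposition \ref{prop:isolated}.

In particular, the smooth family over $T\setminus\{0\}$ has no smooth projective extension over $T$, although the missing set has codimension three. So the purity theorems of Moret-Bailly \cite{mb} for curves and of Grothendieck \cite{gro} for abelian schemes in characteristic zero have no analogue for Calabi--Yau or canonically polarised manifolds of dimension at least four.

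\subsection{Sweeping out a cone}

Statement (ii) will follow from (i) because $T\setminus\{0\}$ is simply connected. The task is therefore to find a singularity that occurs only in codimension greater than one and that cannot be removed by changing the central fibre.

We start with Pinkham's method \cite{pin} of sweeping out a cone by linear sections. Applied to the cone over $\mathrm{Gr}(2,5)$, whose dual variety has codimension three, it gives a family of Fano fourfolds over $\C^3$ that fails to be smooth at a single point. Passing to hypersurfaces in the product with a projective space keeps the local structure of this family and makes the canonical bundle trivial or ample. The singular fibre then carries a holomorphic form of top degree. This allows us to exclude smooth fillings by a variant of the argument of Matsusaka--Mumford \cite{mm}.

To our knowledge, the use of small dual varieties to produce families whose singular members have high codimension goes back to Ramanujam \cite{ram} and Mumford \cite{mum}. See Ein \cite{ein} for the geometry of such varieties and Biran--Jerby \cite{bj} for their symplectic topology. Their singular hyperplane sections are uniruled and have singular loci of positive dimension. We cut the cone instead, which makes the singularity isolated. This is what permits the passage to hypersurfaces without creating further singular fibres.

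\subsection{Relevance of the Grassmannian}

Two properties of $\mathrm{Gr}(2,5)$ enter the proof. Its dual variety is not a hypersurface, and its anticanonical class is a sufficiently large multiple of the hyperplane class. The scrolls $\PP^1\times\PP^k$, $k\geq2$, share the first property and would lead to fibres of smaller dimension. But the cones over them are not $\Q$-Gorenstein, so they do not give limits with trivial or ample canonical bundle. We make no claim about dimensions two and three.

\section{The model family}
\label{sec:model}

In this section we construct the family of Fano fourfolds and describe its fibres.

\subsection{A net of skew forms}

Set $E=\C^5$, and let $C\subset\Lambda^2E$ be the cone of decomposable bivectors. It has dimension $7$, is smooth outside the origin, and is Cohen--Macaulay by \cite{hoch}. Its projectivisation
\[
G=\mathrm{Gr}(2,5)\subset\PP^9
\]
has degree $5$ and canonical class $-5H$, where $H$ denotes the hyperplane class.

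We identify the dual space of $\Lambda^2E$ with the space of skew forms on $E$. The non-zero forms of rank at most two define a $6$-dimensional subvariety of the dual $\PP^9$, which a general plane does not meet. Hence there are skew forms $\ell_1,\ell_2,\ell_3$ all of whose non-trivial linear combinations have rank four. We regard them as a linear map
\[
\ell=(\ell_1,\ell_2,\ell_3)\colon\Lambda^2E\longrightarrow\C^3 .
\]

\begin{lem}
\label{lem:submersion}
The restriction of $\ell$ to $C\setminus\{0\}$ is a submersion.
\end{lem}

\begin{proof}
The tangent space of $C$ at $u_1\wedge u_2\neq0$ is $u_1\wedge E+u_2\wedge E$. If $\ell$ is not surjective on this space, then a non-trivial linear combination of the $\ell_i$ vanishes on it. The kernel of this skew form contains $u_1$ and $u_2$, so its rank is less than four. This is a contradiction.
\end{proof}

\subsection{Linear sections of the cone}
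\label{subsec:sections}

Let $\overline C\subset\PP(\C\oplus\Lambda^2E)=\PP^{10}$ be the projective cone over $G$, with vertex $v=[1:0]$. We define
\[
\BB:=\big\{\big([x_0:x],t\big)\in\overline C\times\C^3\;\big|\;\ell(x)=x_0t\big\}
\]
and write $B_t$ for the fibre over $t\in\C^3$.

\begin{lem}
\label{lem:model}
The projection $\BB\to\C^3$ is flat, with Cohen--Macaulay fibres of dimension four. It is smooth at all points other than $(v,0)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:submersion} the map $(x_0,x)\mapsto\ell(x)-x_0t$ is a submersion on $\C\times(C\setminus\{0\})$ for each $t$. Hence the projection is smooth of relative dimension four wherever $x\neq0$. If $x=0$, then $x_0\neq0$, and the equations force $t=0$.

It follows that the three equations cut out $\BB$ in codimension three from the Cohen--Macaulay variety $\overline C\times\C^3$, and likewise each $B_t$ from $\overline C$. So $\BB$ and its fibres are Cohen--Macaulay. Since the base is smooth and all fibres have the expected dimension, the projection is flat.
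\end{proof}

\subsection{The smooth fibres}
\label{subsec:smoothB}

Let $t\neq0$. After a linear change of coordinates on $\C^3$ we can assume $t=(1,0,0)$. Eliminating $x_0=\ell_1(x)$ we obtain
\[
B_t\cong G\cap\{\ell_2=\ell_3=0\}.
\]
Both successive hyperplane sections are transverse by Lemma \ref{lem:submersion}. The Lefschetz hyperplane theorem and adjunction show that $B_t$ is connected and simply connected, with
\[
H^2(B_t;\Z)=\Z H,\qquad K_{B_t}=-3H .
\]
By Kodaira vanishing, $H^i(B_t,\OO)=0$ for all $i>0$.

\subsection{The central fibre}
\label{subsec:centralB}

The fibre $B_0$ is the projective cone over
\[
V:=G\cap\PP(\ker\ell),
\]
a smooth connected threefold of degree $5$ with $K_V=-2H$. Being Cohen--Macaulay and generically smooth, $B_0$ is reduced. Its vertex has multiplicity $5$ and is therefore a singular point.

Let $\sigma\colon\widetilde B_0\to B_0$ be the blow-up of $v$. Projection from $v$ exhibits $\widetilde B_0$ as a $\PP^1$-bundle $p\colon\widetilde B_0\to V$. It has two disjoint sections, the exceptional divisor $D$ and the divisor $\{x_0=0\}$. The class of the latter is $\sigma^*H=p^*H+D$. The relative canonical class is minus the sum of the two sections, so that
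\begin{equation}
\label{eq:canonical}
K_{\widetilde B_0}=-\sigma^*H-D-2p^*H=-3\sigma^*H+D .
\end{equation}

\section{A family of hypersurfaces}
\label{sec:hyp}

Fix $n\geq4$ and $e\in\{0,1\}$, and set $m=n-3\geq1$. The value $e=0$ will give the Calabi--Yau family and $e=1$ the canonically polarised one. We denote by $H_1$ and $H_2$ the hyperplane classes of the factors of $\PP^{10}\times\PP^m$, and also their pull-backs.

\subsection{The equation}

Let $F(x_0,x;y)$ be a general bihomogeneous polynomial on $\PP^{10}\times\PP^m$ of bidegree
\[
(3+e,\;m+1+e).
\]
By Bertini's theorems we can assume the following.
\begin{enumerate}
\item[(a)] The polynomial $F(1,0;\,\cdot\,)$ vanishes transversely along a smooth hypersurface $Z\subset\PP^m$.
\item[(b)] On $(B_0\setminus\{v\})\times\PP^m$ the polynomial $F$ vanishes transversely.
\item[(c)] The zero set of $F$ in $B_0\times\PP^m$ is irreducible.
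\end{enumerate}
We define
\[
\XX:=\{F=0\}\subset\BB\times\PP^m
\]
and write $X_t\subset B_t\times\PP^m$ for its fibres.

\begin{lem}
\label{lem:family}
Over a sufficiently small ball $T\subset\C^3$ about the origin, $\XX$ is flat of relative dimension $n$, and the projection is smooth outside the subset $\{v\}\times Z$ of $X_0$.
\end{lem}

\begin{proof}
By (b) and Lemma \ref{lem:model} the projection is smooth near each point of $X_0\setminus(\{v\}\times Z)$. Near a point of $\{v\}\times Z$ we work in affine charts. By (a) and the implicit function theorem, the equation $F=0$ expresses one coordinate of $\PP^m$ as a holomorphic function of the other coordinates of $\PP^{10}\times\PP^m$. Hence near this point there is an isomorphism of germs
\begin{equation}
\label{eq:product}
\XX\cong\big(\BB,(v,0)\big)\times(\C^{m-1},0)
\end{equation}
over $\C^3$. By Lemma \ref{lem:model} the assertions hold on a neighbourhood of $X_0$ in $\XX$. As the projection is proper, this neighbourhood contains all fibres over a small ball.
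\end{proof}

From now on $\XX$ denotes the family over $T$.

\subsection{The singular fibre}

The following properties of $X_0$ will obstruct smooth fillings.

\begin{lem}
\label{lem:central}
The fibre $X_0$ is reduced, irreducible and singular. It has a resolution that carries a non-zero holomorphic $n$-form.
\end{lem}

\begin{proof}
The first statement follows from (b), (c), the product decomposition \eqref{eq:product} and Section \ref{subsec:centralB}. Note that $Z$ is not empty.

By (a) and (b) the pull-back of $F$ vanishes transversely on $\widetilde B_0\times\PP^m$. Its zero set $\widetilde X_0$ maps isomorphically to $X_0$ outside the divisor $D\times Z$, so it is a resolution. Adjunction and \eqref{eq:canonical} give
\[
K_{\widetilde X_0}=e(H_1+H_2)+D\times Z ,
\]
which is effective.
\end{proof}

\subsection{Topology of the smooth fibres}
\label{subsec:smoothX}

For $t\neq0$ the fibre $X_t$ is a smooth ample divisor of dimension $n\geq4$ in $B_t\times\PP^m$. By Section \ref{subsec:smoothB} and the Lefschetz hyperplane theorem, $X_t$ is connected and simply connected, $H^i(X_t,\OO)=0$ for $0<i<n$, and
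\[
\mathrm{Pic}(X_t)=H^2(X_t;\Z)=\Z H_1\oplus\Z H_2 .
\]
Adjunction yields $K_{X_t}=e(H_1+H_2)$. Thus $X_t$ is Calabi--Yau for $e=0$ and canonically polarised for $e=1$.

\subsection{The K\"ahler cone}

No K\"ahler classes are gained by passing from $B_t\times\PP^m$ to $X_t$.

\begin{lem}
\label{lem:cone}
For $t\neq0$ and $a,b\in\R$, the class $aH_1+bH_2$ is K\"ahler on $X_t$ if and only if $a,b>0$. If $a$ and $b$ are positive integers, then
\[
(aH_1+bH_2)^n\geq a+b\qquad\text{on }X_t .
\]
\end{lem}

\begin{proof}
If $a,b>0$, the class is K\"ahler already on $\PP^{10}\times\PP^m$. For the converse it suffices to show that each of the two projections contracts a curve in $X_t$.

The fibres of $X_t\to\PP^m$ have dimension at least three. If $m\geq2$, the fibres of $X_t\to B_t$ have positive dimension. If $m=1$, then $F$ is a binary form in $y$ with $3+e\leq4$ coefficients. These are homogeneous polynomials of positive degree on $\PP^{10}$, so they have a common zero $q$ on the projective fourfold $B_t$. Then $\{q\}\times\PP^1\subset X_t$.

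For the inequality, observe that $H_1$ and $H_2$ are nef and are represented by non-zero effective divisors on $X_t$, while $H_1+H_2$ is ample. Therefore
\[
(aH_1+bH_2)^n\geq(aH_1+bH_2)\cdot(H_1+H_2)^{n-1}\geq a+b .\qedhere
\]
\end{proof}

\section{Monodromy and fillings}
\label{sec:fillings}

We now isolate what has been achieved. Let $\XX\to T$ be any flat projective family of relative dimension $n$ over a ball $T\subset\C^3$ that satisfies the following conditions.
\begin{enumerate}
\item[(A)] The fibres $X_t$, $t\neq0$, are smooth, connected and simply connected.
\item[(B)] The fibre $X_0$ has the properties stated in Lemma \ref{lem:central}.
\item[(C)] Each K\"ahler class on a smooth fibre is the restriction of the class of a closed $2$-form on $\XX\setminus X_0$ that is K\"ahler on all fibres.
\item[(D)] For each $d$ there are finitely many relatively ample line bundles on $\XX$ such that every ample line bundle of self-intersection number $d$ on a smooth fibre is the restriction of one of them.
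\end{enumerate}
The families of Section \ref{sec:hyp} are of this kind. Indeed, (A) is contained in Section \ref{subsec:smoothX}. Conditions (C) and (D) follow from Lemma \ref{lem:cone}, using positive combinations of the two Fubini--Study forms for (C).

\subsection{The symplectic monodromy}

Here only (A) and (C) are needed.

\begin{prop}
\label{prop:monodromy}
Let $\gamma\colon\partial\D\to T\setminus\{0\}$ be a smooth loop, where $\D$ is the closed unit disc. Let $\omega_\theta$, $\theta\in\partial\D$, be a smooth family of K\"ahler forms on $X_{\gamma(\theta)}$ with locally constant cohomology class. Then the monodromy along $\gamma$ is Hamiltonian isotopic to the identity.
\end{prop}

\begin{proof}
By (C) there is a closed, fibrewise K\"ahler form $\Omega$ whose restriction to $X_{\gamma(\theta)}$ is cohomologous to $\omega_\theta$ for one $\theta$, and hence for all. Since $T\setminus\{0\}\simeq S^5$, the loop extends to a smooth map $\gamma\colon\D\to T\setminus\{0\}$ with $\gamma(r\theta)=\gamma(\theta)$ for $r\geq1/2$.

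Choose a smooth function $\chi\colon[0,1]\to[0,1]$ that vanishes on $[0,1/2]$ and satisfies $\chi(1)=1$. On the fibre of $\gamma^*\XX$ over $z=r\theta$ we consider the K\"ahler form
\[
\omega_z:=\big(1-\chi(r)\big)\,\Omega|_{X_{\gamma(z)}}+\chi(r)\,\omega_\theta .
\]
In a smooth trivialisation of $\gamma^*\XX$ these are cohomologous symplectic forms on a fixed closed manifold. Moser's argument along the radii of $\D$ gives diffeomorphisms $\varphi_z$, depending smoothly on $z$, with $\varphi_z^*\omega_z=\omega_0$.

Thus the family over $\partial\D$ is symplectically a product, and its monodromy is symplectically isotopic to the identity. The isotopy is Hamiltonian because the fibres are simply connected.
\end{proof}

\subsection{Absence of smooth limits}

As $t$ tends to the origin, the manifolds $X_t$ leave every compact family of smooth projective varieties.

\begin{prop}
\label{prop:nolimit}
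Let $\YY\to S$ be a smooth projective family over a complex manifold. Let $s_j\to s_*$ in $S$, and let $t_j\to0$ with $t_j\in T\setminus\{0\}$. Then $Y_{s_j}\cong X_{t_j}$ holds for at most finitely many $j$.
\end{prop}

We argue by contradiction and assume that $Y_{s_j}\cong X_{t_j}$ for all $j$. During the proof we freely pass to subsequences and shrink $S$ and $T$ around $s_*$ and $0$. In particular, all fibres $Y_s$ are connected of dimension $n$.

\subsubsection{Projective embeddings}
\label{subsubsec:embed}

Let $A$ be a relatively ample line bundle on $\YY$. Its self-intersection number on the fibres is constant. By (D) we can assume that there is a single relatively ample line bundle $L$ on $\XX$ such that all the isomorphisms $Y_{s_j}\cong X_{t_j}$ identify $A$ with $L$.

We replace $A$ and $L$ by the same high power, so that they are very ample and without higher cohomology on $Y_{s_*}$ and $X_0$, respectively. By flatness their direct images are then free near $s_*$ and $0$ and commute with base change. The isomorphisms show that both direct images have the same rank $N+1$. We obtain embeddings
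\[
\YY\subset\PP^N\times S,\qquad\XX\subset\PP^N\times T
\]
that are given by a complete linear system on each fibre. All fibres are reduced, so none of them is contained in a hyperplane. Moreover, there are $g_j\in\mathrm{GL}_{N+1}(\C)$ with $g_j(Y_{s_j})=X_{t_j}$.

\subsubsection{An arc of projective transformations}
\label{subsubsec:arc}

Let $\mathbb M$ be the projective space of non-zero $(N+1)\times(N+1)$-matrices. By compactness we can assume that $[g_j]\to[g_*]$ in $\mathbb M$.

The subset $\XX\subset\PP^N\times T$ is defined by homogeneous polynomials $P(t;\,\cdot\,)$ with coefficients holomorphic in $t$. Since $\YY\to S$ is a submersion, there are a ball $U\subset\C^n$ and a holomorphic map $\eta\colon S\times U\to\C^{N+1}\setminus\{0\}$ such that $[\eta(s,\,\cdot\,)]$ parametrises an open subset of $Y_s$ for each $s$. The equations
\[
P\big(t;g\,\eta(s,u)\big)=0\qquad\text{for all $P$ and all $u\in U$}
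\]
define a closed analytic subset $I\subset S\times T\times\mathbb M$. Let $I'\subset I$ be the analytic subset on which $t=0$ or $\det g=0$. For $t\neq0$ both $Y_s$ and $X_t$ are irreducible of dimension $n$. Hence $I\setminus I'$ consists precisely of the triples $(s,t,[g])$ with $t\neq0$, $g$ invertible and $g(Y_s)=X_t$.

The point $(s_*,0,[g_*])$ lies in the closure of $I\setminus I'$. By the curve selection lemma there is a holomorphic arc
\[
\Delta\longrightarrow I,\qquad\lambda\longmapsto\big(s(\lambda),t(\lambda),[g(\lambda)]\big),
\]
that sends $0$ to this point and $\Delta\setminus\{0\}$ into $I\setminus I'$. Here $g(\lambda)$ is a holomorphic matrix with $g(0)\neq0$. Pulling back along the arc we get a smooth family $Y\to\Delta$ with central fibre $Y_0=Y_{s_*}$ and a flat family $X\to\Delta$ with central fibre $X_0$, such that
\[
g(\lambda)(Y_\lambda)=X_\lambda\qquad\text{for }\lambda\neq0 .
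\]

\subsubsection{The limit transformation}

It remains to show that $g(0)$ is invertible.

\begin{proof}[{\bf Proof of Proposition \ref{prop:nolimit}}]
Consider the meromorphic map
\[
\varphi\colon Y\dashrightarrow\PP^N,\qquad(y,\lambda)\longmapsto g(\lambda)y .
\]
It is holomorphic outside $Y_0\cap\PP(\ker g(0))$. This is a proper analytic subset of $Y_0$, because $Y_0$ lies in no hyperplane.

After shrinking $\Delta$, Hironaka's elimination of indeterminacy \cite{hir,bm} gives a finite composition $Y'\to Y$ of blow-ups with smooth centres over $\lambda=0$ such that $\varphi$ lifts to a holomorphic map $\psi\colon Y'\to\PP^N$. The central fibre of $Y'$ consists of the strict transform of $Y_0$ and finitely many exceptional divisors. As $Y$ is smooth, each exceptional divisor is bimeromorphic to a projective bundle with fibres of positive dimension.

By continuity $\psi$ maps the central fibre of $Y'$ into $X_0$. The flat map $X\to\Delta$ is open, so every point of $X_0$ is a limit of points of the fibres $X_\lambda$, $\lambda\neq0$. Since $Y'\to\Delta$ is proper, $\psi$ maps the central fibre onto $X_0$. Because $X_0$ is irreducible, there is a component $\Gamma$ of the central fibre with $\psi(\Gamma)=X_0$.

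The map $\Gamma\to X_0$ is generically finite. Hence the $n$-form provided by (B) pulls back to a non-zero holomorphic $n$-form on any smooth compact model of $\Gamma$. A projective bundle of dimension $n$ with fibres of positive dimension carries no such form. Therefore $\Gamma$ is the strict transform of $Y_0$.

This means that the linear map $g(0)$ sends $Y_0\setminus\PP(\ker g(0))$ onto a dense subset of $X_0$. As $X_0$ lies in no hyperplane, $g(0)$ is surjective and thus invertible. So $g(0)$ is a projective transformation taking the manifold $Y_0$ onto the reduced variety $X_0$. But $X_0$ is singular, which is the desired contradiction.
\end{proof}

\subsection{Conclusion}

The argument that follows applies to every family with the properties (A)--(D) whose smooth fibres satisfy $H^2(X_t,\OO)=0$.

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
We take the family of Section \ref{sec:hyp} with $e=0$ or $e=1$. Statement (i) and its canonically polarised version are Lemma \ref{lem:family} and Section \ref{subsec:smoothX}. Statement (ii) is Proposition \ref{prop:monodromy}, applied to the image under $c$ of a circle about the origin.

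Suppose that $Y$ is a smooth filling of $c^*\XX$. Hodge numbers are locally constant near a K\"ahler fibre, so $H^2(Y_0,\OO)=0$. By Kodaira's embedding theorem $Y_0$ carries an ample line bundle. Again because $H^2(Y_0,\OO)=0$, this bundle extends to a neighbourhood of $Y_0$ in $Y$. Hence $Y$ is a smooth projective family over a smaller disc. For any sequence $\lambda_j\to0$ of small non-zero numbers we have
\[
Y_{\lambda_j}\cong X_{c(\lambda_j^k)},\qquad 0\neq c(\lambda_j^k)\longrightarrow0 .
\]
This contradicts Proposition \ref{prop:nolimit} and proves (iii).
\end{proof}

\begin{rem}
The proof of (ii) is not specific to symplectic structures. Any invariant of smooth projective manifolds that forms a locally constant sheaf in smooth projective families, compatibly with base change, is constant over $T\setminus\{0\}$. So in dimension at least four, trivial monodromy on such an invariant never suffices for the existence of a smooth filling.
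\end{rem}

\section{Appendix: Isolated singularities}

The singular locus of $X_0$ in Section \ref{sec:hyp} has dimension $n-4$, and the smooth fibres have Picard number two. In dimensions divisible by four, double covers give smaller examples in both respects.

\subsection{Larger Grassmannians}
\label{subsec:larger}

Let $k\geq2$ and $n=4k-4$, and replace $E$ in Section \ref{sec:model} by $\C^{2k+1}$. The skew forms on $E$ of rank at most $2k-2$ have codimension three. Hence there is a three-dimensional space of skew forms whose non-zero members have one-dimensional kernel. Lemmas \ref{lem:submersion} and \ref{lem:model} hold with the same proofs, now in relative dimension $n$.

The canonical class of $\mathrm{Gr}(2,2k+1)$ is $-(2k+1)H$. Thus for $t\neq0$ the fibre $B_t$ is a simply connected Fano manifold with $H^2(B_t;\Z)=\Z H$ and $K_{B_t}=-(2k-1)H$. The fibre $B_0$ is the singular cone over a manifold $V$ with $K_V=-(2k-2)H$, and \eqref{eq:canonical} becomes
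\[
K_{\widetilde B_0}=-(2k-1)\sigma^*H+(2k-3)D .
\]

\subsection{Double covers}

Set $r=2k-1+e$ with $e\in\{0,1\}$. Choose a hypersurface of degree $2r$ in $\PP(\C\oplus\Lambda^2E)$ that misses $v$ and is transverse to $B_0$. It is transverse to $B_t$ for all $t$ in a small ball $T$. Let $\XX\to\BB|_T$ be the double cover branched along this hypersurface, defined by the line bundle $\OO(r)$.

\begin{prop}
\label{prop:isolated}
The family $\XX\to T$ has all the properties stated in Theorem \ref{thm:main}, with Calabi--Yau fibres for $e=0$ and canonically polarised fibres for $e=1$. The smooth fibres have Picard number one, and $X_0$ has exactly two singular points.
\end{prop}

\begin{proof}
The family is flat and projective, and it is smooth outside the two preimages of $(v,0)$. Let $t\neq0$. The ramification divisor is a smooth ample divisor of dimension $n-1\geq3$ in both $X_t$ and $B_t$. Applying the Lefschetz hyperplane theorem on either side shows that $X_t$ is connected and simply connected with $H^2(X_t;\Z)=\Z H$. The direct image of $\OO_{X_t}$ on $B_t$ is $\OO\oplus\OO(-r)$, so $H^i(X_t,\OO)=0$ for $0<i<n$ by Kodaira vanishing. Hence $\mathrm{Pic}(X_t)=\Z H$, and the ramification formula gives $K_{X_t}=eH$. As $H$ is relatively ample on $\XX$, conditions (A), (C) and (D) hold.

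The fibre $X_0$ is reduced and irreducible, because the branch divisor is reduced and non-empty. It is singular at the two preimages of $v$. The induced double cover of $\widetilde B_0$ is a resolution. By Section \ref{subsec:larger} its canonical class is the pull-back of $e\,\sigma^*H+(2k-3)D$, which is effective. This proves (B), and Section \ref{sec:fillings} applies.
\end{proof}

\end{document}
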